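# Colliding contact points: Campana's rational connectedness conjecture and strong approximation over complex function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Campana's conjecture that a smooth projective orbifold pair, with integral or infinite multiplicities, is rationally connected if and only if it is slope rationally connected. The main step is strong approximation for every $\mathbb A^1$-connected variety over the function field of a complex curve. We also show that every smooth rationally connected variety, proper or not, is strongly rationally connected. The proofs let contact points collide on a fixed domain curve and take the limit as a naive quasimap.

## 1. Introduction

We work over $\mathbb C$. Varieties are irreducible and quasi-projective. A *line* in $U$ is a morphism $g:\mathbb A^1\to U$. A smooth variety $U$ is *$\mathbb A^1$-connected* if some algebraic family of lines has dominant evaluation $g\mapsto(g(0),g(1))\in U\times U$.

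An *orbifold pair* is a smooth projective variety $X$ with a divisor
$$\Delta=\sum(1-1/m_i)D_i,\qquad m_i\in\{2,3,\dots\}\cup\{\infty\},$$
whose support has simple normal crossings (snc). A *$\Delta$-curve* is a nonconstant map $g:\mathbb P^1\to X$, not contained in $\operatorname{Supp}\Delta$, such that $g^*D_i$ is divisible by $m_i$ if $m_i<\infty$, and is supported at $\infty$ if $m_i=\infty$. These are divisible orbifold rational curves in the sense of [Ca1]. Non-integral multiplicities are not considered here.

On a Kawamata cover $\kappa:X'\to X$, the forms $dx_i/x_i^{1-1/m_i}$ and the regular forms generate the orbifold cotangent bundle $\Omega'$ [CP, §5]. The pair is *slope rationally connected* if, for some movable curve class $\alpha$ on $X$, every nonzero subsheaf of $\Omega'$ has negative degree on $\kappa^*\alpha$.

### Results

**Theorem A** (Campana's conjecture [Ca2, Conjecture 11.5]). *Let $(X,\Delta)$ be an orbifold pair of positive dimension.*

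1. *A general point of $X$ lies on a $\Delta$-curve if and only if $K_X+\Delta$ is not pseudo-effective.*
2. *Two general points lie on a $\Delta$-curve if and only if $(X,\Delta)$ is slope rationally connected. In that case every finite subset of $X\setminus\lfloor\Delta\rfloor$ lies on a $\Delta$-curve.*

**Theorem B** (strong approximation). *Let $B$ be a smooth affine curve and $\pi:\mathcal U\to B$ a smooth surjective morphism of varieties with $\mathbb A^1$-connected general fibre. Then $\pi$ has a regular section, which can be chosen with prescribed finite jets at finitely many points of $B$.*

*Consequently, every smooth, geometrically $\mathbb A^1$-connected variety over the function field of a complex curve satisfies strong approximation off any nonempty finite set of places.*

For example, this applies to smooth complete intersections of type $(d_1,\dots,d_c)$ in $\mathbb A^n$, smooth at infinity, whenever $\sum d_i<n$. This bound is sharp (Corollary 5.1).

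**Theorem C** (strong rational connectedness). *Let $U$ be a smooth variety containing a very free curve $\mathbb P^1\to U$. Then every finite subset of $U$ lies on a very free curve $\mathbb P^1\to U$.*

### Previous results

**Orbifold rational curves.** Open surfaces were treated by Keel–McKernan [KM] and Zhu [Zh]. Jovinelly–Lehmann–Riedl [JLR] and Lehmann–Tanimoto [LT] constructed free curves of higher genus on log Fano pairs. Chen and Tseng, building on work of Guo and Xie, proved logarithmic bend-and-break [CT1]. They then proved Campana rational connectedness for klt pairs with $-(K_X+\Delta)$ nef and big [CT2]. Rational connectedness of the smooth locus of a klt Fano variety is proved in [Fr].

Theorem A(2) needs neither a Fano nor a klt hypothesis. Part (1) is listed as open in [CT2], but it follows quickly from [CT1] and [BDPP]. The substance is part (2).

**Approximation.** For proper rationally connected fibrations, sections exist [GHS] and weak approximation holds at good places [HT1]. Weak approximation at all places appears in recent preprints; see [Wu] and the work reported there. For Campana sections see [CLT, Wu].

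For integral points, the best results I know are Zariski density when the boundary is smooth and rationally connected with effective nontrivial normal bundle [HT2], and Chen–Zhu's strong approximation theorem [CZ1]. The latter needs a form of $\mathbb A^1$-simple connectedness, which for complete intersections requires a bound on $\sum d_i^2$.

**Strong rational connectedness.** The question goes back to [Ko, IV.3.9.4] and [HT3]. It was settled for smooth loci of log del Pezzo surfaces [Xu] and of complete toric varieties [CS]. With [Fr], Theorem C settles it for smooth loci of all klt Fano varieties.

The only recent preprint on which the proofs rely is [CT1], and only for Theorem A.

### Method

Lian and Sakran [LS] count log curves with fixed domain by allowing the contact points to collide. Their limits are *naive quasimaps*: tuples of sections that may have base points, rather than stable log maps. We use this idea to prove existence.

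We send all contact points to infinity as a parameter $t$ tends to $0$. This gives maps $w\mapsto\sigma(w,t,b)$ that avoid the boundary on discs of radius about $1/|t|$, where $b$ is the value at the centre. The limit at $t=0$ may be very degenerate, but we never need to analyse it. We substitute $t=\lambda/w$ and choose $b$ as a function of $t$ so that the result extends across $w=0$. This produces an entire curve, and the existence of the naive limit makes it algebraic.

Two further ideas are borrowed. Step 1 of Proposition 4.2 is an analytic form of comb smoothing [Ko, GHS]; similar insertions of rational curves appear in [Wu], following Gournay and Du–Guo–Xie. The rescaling of a multisection in Step 2 is in the spirit of [GHS, TZ].

## 2. Standard facts

**Countability.** For a projective curve $C$ and a projective variety $X$, the scheme $\operatorname{Hom}(C,X)$ is a countable union of schemes of finite type. Conditions such as "$f$ maps $C^\circ$ into $U$" are constructible. Suppose the maps satisfying such a condition realize a set of data, for example pairs of points, that is not contained in a countable union of proper subvarieties. Then a single algebraic family realizes a Zariski-dense set of data.

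**Log deformations** ([KM, §5], [CLT, §2]). Let $(X,D)$ be an snc compactification of $U$, and put $\mathcal T=T_X(-\log D)$. Let $f:C\to X$ be a map from a nodal projective curve such that $f^{-1}(D)$ is a finite set of smooth points. We deform $f$ so that each $f^*D_i$ stays fixed or, if $C$ is deformed, follows a prescribed relative divisor. Local lifts exist and form a torsor under $f^*\mathcal T$. So for fixed $C$ the tangent space is $H^0(f^*\mathcal T)$, and there are no obstructions if $H^1(f^*\mathcal T)=0$.

Call $f:\mathbb P^1\to X$ *log free* if it meets $U$ and $f^*\mathcal T$ is nef. We use the following consequences.

* If $f$ is log free, evaluation at a point of $f^{-1}(U)$ is smooth on the deformation space. Hence a general deformation of a log free line avoids any given closed subset of codimension at least two in $U$.
* If $f^*\mathcal T$ is ample, then evaluation at two such points is smooth, and so is evaluation of the 1-jet at one.
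* In a family of lines, the contact orders at $\infty$ are generically constant. By generic smoothness, the general member of a covering family is log free. It has $f^*\mathcal T$ ample if the two-point evaluation is dominant.

**The very free locus** ([Ko, IV.3.9.4]). If a smooth variety $U$ contains a very free curve, there is a dense open set $U^{\rm vf}$ with two properties. Every finite subset of $U^{\rm vf}$ lies on a very free curve in $U$. Every complete rational curve in $U$ that meets $U^{\rm vf}$ is contained in $U^{\rm vf}$.

## 3. From colliding points to lines

**Lemma 3.1** (naive limits). *Let $C$ be a smooth projective curve with a local coordinate $z$ at a point $p$, and let $X\subset\mathbb P^N$ be projective. Let $S$ be a smooth curve with a local coordinate $s$ at a point $o$, and let $V$ be a smooth variety. Suppose that a constructible set $M\subset S\times V\times\operatorname{Hom}(C,X)$, of finite type, dominates $S\times V$.*

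*Let $b$ be local coordinates centred at a general point of $V$. Then there are an integer $k\ge1$ and a holomorphic family of maps $f_{t,b}$, for small $b$ and small $t\neq0$, such that $(s=t^k,b,f_{t,b})\in M$. Near $p$,*
$$f_{t,b}(z)=[\phi_0(z,t,b):\dots:\phi_N(z,t,b)],\tag{1}$$
*where the $\phi_i$ are holomorphic near the origin and have no common zero with $t\ne0$.*

*Proof.* Choose a subvariety $M'\subset M$ that is dominant and generically finite over $S\times V$. Let $W$ be the normalization of $S\times V$ in $\mathbb C(M')$, and let $W_o$ be a component of the preimage of $o\times V$.

Near a general point of $W_o$, the variety $W$ is smooth and its map to $S\times V$ has the form $(t,b)\mapsto(t^k,b)$. Moreover $W\dashrightarrow M'$ is defined there for $t\ne0$. This gives $f_{t,b}$.

Near a smooth point, the evaluation map $C\times W\dashrightarrow\mathbb P^N$ is given by regular functions without a common factor. Their common zeros form its indeterminacy locus, which lies in $\{t=0\}$. ∎

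For the next lemma, let $C_1\subset\mathbb P^1$ be a nonempty finite union of open discs with disjoint closures. Let $C_0$ be the complement of smaller concentric closed discs, and put $C_{01}=C_0\cap C_1$.

**Lemma 3.2** (patching). *Let $\gamma(z,v,\lambda,\epsilon)\in\mathbb C^n$ be holomorphic for $z$ near $\overline{C_{01}}$ and $(v,\lambda,\epsilon)$ near $0\in\mathbb C^n\times\mathbb C^I\times\mathbb C^J$. Assume that $\gamma(z,0,0,0)=0$ and that $G=\partial_v\gamma(z,0,0,0)$ is invertible. Let $E$ be the bundle on $\mathbb P^1$ with transition matrix $G$. Assume that the cocycles $\gamma_j=\partial_{\epsilon_j}\gamma(z,0,0,0)$ span $H^1(E)$.*

*Then for small $\lambda$ there are $\epsilon\in\mathbb C^J$ and bounded holomorphic maps $u:C_0\to\mathbb C^n$, $v:C_1\to\mathbb C^n$, all tending uniformly to $0$ with $\lambda$, such that*
$$u(z)=\gamma(z,v(z),\lambda,\epsilon)\quad\text{on }C_{01}.$$

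*Proof.* The expression $u-\gamma(\cdot,v,\lambda,\epsilon)$ defines a holomorphic map near $0$ between Banach spaces of bounded holomorphic functions. Its derivative in $(u,v,\epsilon)$ is
$$(u,v,\epsilon)\longmapsto u-Gv-\textstyle\sum\epsilon_j\gamma_j .$$
The kernel is finite-dimensional, because $H^0(E)$ is.

Since $C_0$ and $C_1$ are Stein, every bounded holomorphic map on $C_{01}$ has this form for some holomorphic $u,v$. These are automatically bounded. Indeed, on the inner half of each annulus $v$ is bounded, hence so is $u$. On the outer half $u$ is bounded, hence so is $v$.

The derivative therefore has a bounded right inverse, and the implicit function theorem applies. ∎

**Lemma 3.3** (diagonal substitution). *Let $\mathcal U\subset\mathbb A^1\times\mathbb P^N$ be a smooth variety with projection $\pi$ to $\mathbb A^1$. Let $(w,y)$, with $w=\pi$, be local coordinates centred at a point $x_0$. Let $\sigma(w,t,b)\in\mathcal U$ be holomorphic for $0<|t|<\delta$, $|wt|<\delta$, $|b|<\delta$. Assume:*

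* *$\pi\sigma(w,t,b)=w$, and $\sigma(0,t,b)$ has coordinates $(0,b)$;*
* *the $\mathbb P^N$-component of $\sigma(z/t,t,b)$ has the form (1).*

*Then for small $\lambda\ne0$ there are a holomorphic map $b(t)$ on $|t|<\delta/2$ and an algebraic section $g:\mathbb A^1\to\mathcal U$ with $g(0)=x_0$ and*
$$g(w)=\sigma\bigl(w,\lambda/w,b(\lambda/w)\bigr)\qquad\text{for }|w|>2|\lambda|/\delta .\tag{2}$$

*Proof.* On the $t$-sphere take $C_1=\{|t|<\delta/2\}$ and $C_0=\{|t|>\delta/4\}\cup\{\infty\}$. Put
$$\gamma(t,v,\lambda)=t\cdot y\bigl(\sigma(\lambda/t,t,v)\bigr).$$
Then $\gamma(t,v,0)=tv$, so $E=\mathcal O(-1)^n$ and $H^1(E)=0$. Lemma 3.2, with $J=0$, gives $u$ and $v$. Set $b=v$.

Write $t=\lambda/w$. For $t\in C_1\setminus\{0\}$, define $g(w)$ by (2). For $t\in C_0$, let $g(w)$ be the point with coordinates $(w,u(t)/t)$. The two definitions agree on the overlap. They give a holomorphic section $\mathbb C\to\mathcal U$ with $g(0)=x_0$.

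Near $w=\infty$, that is near $t=0$, its $\mathbb P^N$-component is $[\phi_i(\lambda,t,b(t))]$. This extends across $t=0$, so $g$ is algebraic. ∎

**Proposition 3.4.** *Let $U$ be a smooth variety, $C^\circ$ a smooth curve, and $p,p'\in C^\circ$. Suppose an algebraic family of maps $f:C^\circ\to U$ has dominant evaluation $f\mapsto(f(p),f(p'))$. Then $U$ is $\mathbb A^1$-connected.*

*Proof.* After shrinking the family, it extends to a family of maps from the completion $C$ to a projective closure of $U$. The map $(f,q)\mapsto(q,f(p),f(q))$ is submersive at some point with $q=p'$, so it is dominant. Thus for general $x_1\in U$, the set of triples $(q,f(p),f)$ with $f(q)=x_1$ dominates $C\times U$.

Let $q$ collide with $p$: apply Lemma 3.1 with $(S,o)=(C,p)$, $s=z$ and $V=U$, at a general point $x_0$. Then
$$\sigma(w,t,b)=\bigl(w,f_{t,b}(t^kw)\bigr)$$
satisfies the hypotheses of Lemma 3.3 for $\mathbb A^1\times U$. Also $\sigma(1,t,b)=(1,x_1)$ for all $t,b$. By (2) we obtain a line with $g(0)=x_0$ and $g(1)=x_1$. Conclude by countability. ∎

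The genus and the number of punctures of $C^\circ$ are arbitrary. So any log curve with $H^1(f^*\mathcal T(-p-p'))=0$ forces $\mathbb A^1$-connectedness, as expected in [JLR] for log Fano pairs.

## 4. Integral sections

In this section $X$ is smooth and projective, and $\pi:X\to\mathbb P^1$ is a surjective morphism of relative dimension $n$. The open set $\mathcal U\subset\pi^{-1}(\mathbb A^1)$ has $\mathbb A^1$-connected general fibre $\mathcal U_w$.

Fix a finite set $\Sigma\subset\mathbb A^1$ such that, over $\mathbb A^1\setminus\Sigma$, the map $\pi$ is smooth and $X\setminus\mathcal U$ is a relative snc divisor. Let $D$ be the closure of that divisor in $X$.

A *spray* at $x\in\mathcal U$ is a holomorphic map $\Psi:\mathcal N\times\mathbb P^1\to X$, where $\mathcal N$ is a neighbourhood of $x$, such that
$$\Psi(x',0)=x',\qquad\pi\Psi(x',\cdot)=\pi(x'),\qquad\Psi(\mathcal N\times\mathbb C)\subset\mathcal U .$$
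Its *direction* is the derivative of $\Psi(x,\cdot)$ at $0$.

**Lemma 4.1.** *At each point of a dense Zariski-open set $\mathcal U^\circ\subset\mathcal U$, the directions of sprays span the vertical tangent space.*

*Proof.* A general fibre contains a line on which its log tangent bundle is ample. By §2, the vectors $g'(0)$ of lines in that fibre fill an open subset of its tangent bundle.

By countability, there is a family $H$ of vertical lines for which $g\mapsto g'(0)$ dominates the vertical tangent bundle. Shrink $H$ so that this map is smooth and the family extends to $H\times\mathbb P^1\to X$. Let $\mathcal U^\circ$ be the image of $g\mapsto g(0)$. Local holomorphic sections of $H\to\mathcal U^\circ$ give the required sprays. ∎

**Proposition 4.2.** *Suppose the locus where $\pi$ is smooth contains a free rational curve $f:\mathbb P^1\to X$ such that $\rho=\pi f$ is nonconstant and $f$ meets $\mathcal U_a$ for every $a\in\Sigma$. Then $\mathcal U\to\mathbb A^1$ has a section.*

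*Proof.* Replace $f$ by a general small deformation. It then meets $\mathcal U^\circ$ and avoids $D\cap\pi^{-1}(\Sigma\cup\{\infty\})$, which has codimension at least two. After composing with a cover of $\mathbb P^1$, assume $e=\deg\rho\ge|\Sigma|$. Choose points $p_a$ with $f(p_a)\in\mathcal U_a$.

Choose the coordinate $z$ on the domain so that $0$ and $\infty$ are general points, and translate the base so that $\rho(0)=0$. Then $0\notin\Sigma$, the fibre $\mathcal U_0$ is irreducible, $f(0)\in\mathcal U$, and $\rho$ has a simple zero at $0$.

Let $R$ be the space of tuples $(\tilde\rho,(\tilde p_a)_{a\in\Sigma})$, where $\tilde\rho$ is a rational function of degree $e$, the $\tilde p_a$ lie in $\mathbb C$, and
$$\tilde\rho(0)=0,\qquad\tilde\rho(\tilde p_a)=a .$$
For fixed distinct nonzero $\tilde p_a$, these are linear conditions on the numerator and denominator of $\tilde\rho$. They are independent because $e\ge|\Sigma|$. So $R$ is open in a projective bundle over a configuration space. In particular it is smooth and irreducible.

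**Step 1: lifting with fixed contact points.** *There is a finite set $Q'\subset\mathbb P^1\setminus\{0\}$ such that every $\lambda=(\tilde\rho,(\tilde p_a),\xi)\in R\times\mathcal U_0$ near $\lambda_0=(\rho,(p_a),f(0))$ admits a map $\tilde f:\mathbb P^1\to X$ with*
$$\pi\tilde f=\tilde\rho,\qquad\tilde f(0)=\xi,\qquad\tilde f(\tilde p_a)\in\mathcal U,\qquad\tilde f^{-1}(D)\subset Q'.\tag{3}$$

Choose rational functions $y=(y_1,\dots,y_n)$ on $X$ such that $(\pi,y)$ is a local isomorphism at a general point of $f(\mathbb P^1)$. Let $Q$ be a finite set containing $0$, $\infty$, $f^{-1}(D)$, and all $z$ for which this fails at $f(z)$.

We now define local models for $\tilde f$. Each sends $z$ into the fibre over $\tilde\rho(z)$, so we specify only the fibre coordinates.

* Away from $Q$, let $\Phi_0(z,u,\lambda)$ be the point near $f(z)$ with $y=y(f(z))+u$.
* Near $q\in Q\setminus\{0\}$, choose coordinates $(\pi,x)$ at $f(q)$ with $D=\{x_1\cdots x_\ell=0\}$, where $\ell\ge0$. Define $\Phi_1(z,v,\lambda)$ by
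$$x_i=x_i(f(z))(1+v_i)\quad(i\le\ell),\qquad x_i=x_i(f(z))+v_i\quad(i>\ell).$$
* Near $0$, choose coordinates $(\pi,x)$ centred at $f(0)$. Define $\Phi_1$ by $x=x(f(z))+x(\xi)+zv$.

At $u=v=0$ and $\lambda=\lambda_0$, the derivatives $\partial_u\Phi_0$ and $\partial_v\Phi_1$ are local frames of a locally free subsheaf $E\subset f^*T_{X/\mathbb P^1}$. The two sheaves agree away from $Q$.

By Lemma 4.1 we can choose general points $q_1,\dots,q_J$ and sprays $\Psi_j$ at $f(q_j)$, with directions $\theta_j$, so that no nonzero section of $E^\vee\otimes\omega_{\mathbb P^1}$ annihilates all the $\theta_j$. Indeed, each new choice can be made to lower the dimension of the space of such sections. By Serre duality, the principal parts $\theta_j/(z-q_j)$ span $H^1(E)$. Near $q_j$ define
$$\Phi_1(z,v,\lambda,\epsilon)=\Psi_j\Bigl(\Phi_0(z,v,\lambda),\frac{\epsilon_j}{z-q_j}\Bigr).$$
For each fixed $\epsilon_j$ this is holomorphic across $q_j$, since $\Psi_j$ is defined on all of $\mathbb P^1$ in its second variable.

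Let $C_1$ be a union of small discs about the points of $Q\cup\{q_j\}$. On the annuli put $\gamma=y(\Phi_1)-y(f(z))$. The associated bundle is $E$, and $\partial_{\epsilon_j}\gamma$ has the class of $\theta_j/(z-q_j)$. So Lemma 3.2 applies, and the local models glue to a holomorphic, hence algebraic, map $\tilde f$.

The first two conditions of (3) hold by construction. The fourth holds with $Q'=f^{-1}(D)\cup\{q_j\}$. The third holds because $\tilde f\to f$ locally uniformly away from the $q_j$ as $\lambda\to\lambda_0$.

**Step 2: colliding the contact points at infinity.** By countability, the solutions of (3) of some fixed degree dominate $R\times\mathcal U_0$. So there is a dense open set $R^\circ\subset R$ over each point of which these solutions dominate $\mathcal U_0$.

Let $\rho_1$ be a function of degree $e$ near $\rho$ with $\rho_1(0)=0$, and let $\rho_1^{-1}$ be its local inverse at $0$. For small $s\ne0$ put
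$$c(s)=\bigl(\rho_1/s,\ (\rho_1^{-1}(as))_{a\in\Sigma}\bigr)\in R .$$
For fixed $s$ and varying $\rho_1$, these points fill a Euclidean open subset of $R$. We may therefore fix $\rho_1$ so that $c(s)\in R^\circ$ for some small $s$.

The equations $\rho_1(\tilde p_a)=as$ define an algebraic curve that is smooth at the origin $o$, with local coordinate $s$. Let $S$ be the smooth locus of its component through $o$. Then $c$ is a rational map $S\dashrightarrow R$ whose image meets $R^\circ$.

Apply Lemma 3.1 with $V=\mathcal U_0$ and $p=0$. It gives maps $f_{t,b}$ satisfying (3) for the parameter $(c(t^k),b)$. Put
$$\sigma(w,t,b)=f_{t,b}\bigl(\rho_1^{-1}(t^kw)\bigr).$$
Then $\pi\sigma=w$, and $\sigma(0,t,b)$ is the point $b$ of $\mathcal U_0$.

If $|t|$ and $|wt|$ are small, then $\rho_1^{-1}(t^kw)\notin Q'$, so $\sigma\notin D$. This gives $\sigma\in\mathcal U$ when $w\notin\Sigma$. When $w\in\Sigma$, the third condition of (3) gives $\sigma\in\mathcal U$.

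Finally, $\sigma(z/t,t,b)=f_{t,b}(\rho_1^{-1}(t^{k-1}z))$ has the form (1). Lemma 3.3 now gives a section. ∎

## 5. Proofs of Theorems C and B

### Proof of Theorem C

Fix $x\in U$ and $x_\infty\in U^{\rm vf}$. By §2, it suffices to join them by a complete rational curve in $U$.

*First we join $x$ to any other point $x'\in U$ by a line.* Let $\overline U$ be an snc compactification. It is rationally connected, so there is a map $h:\mathbb P^1\to\overline U$ with $h(0)=x$, $h(1)=x'$ and $h^*T_{\overline U}(-2)$ nef [Ko, IV.3.9].

Let $X$ be the blow-up of $\mathbb P^1\times\overline U$ at $(0,x)$ and $(1,x')$. Let $\mathcal U$ be the preimage of $\mathbb A^1\times U$ minus the strict transforms of the fibres over $0$ and $1$. The strict transform of the graph of $h$ is a free section that meets $\mathcal U_0$ and $\mathcal U_1$. Proposition 4.2 gives a line $g$ in $U$ with $g(0)=x$ and $g(1)=x'$.

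By countability, and after cutting down the parameter space, we obtain a smooth family of lines $(g_b)_{b\in H}$ such that $g_b(0)=x$ and $b\mapsto g_b(1)$ is étale.

*Next we close up the puncture.* Deformations of a very free curve give a family of maps $c:\mathbb P^1\to U$ with $c(\infty)=x_\infty$ and $c(0)$ general. Apply Lemma 3.1 to the condition $c(0)=g_b(1/s)$, with $V=H$ and $p=\infty$. We obtain maps $c_{t,b}:\mathbb P^1\to U$ with
$$c_{t,b}(0)=g_b(t^{-k}),\qquad c_{t,b}(\infty)=x_\infty .$$

Write $c_{t,b}(1/\zeta)=[\phi(\zeta,t,b)]$ as in (1). The vector $\phi(0,t,b)$ vanishes only where $t=0$. So it equals $t^m$ times a unit times a fixed vector representing $x_\infty$, for some $m\ge0$. Hence for fixed $\lambda\ne0$, uniformly in small $b$,
$$c_{t,b}(\lambda/t^{m+1})\longrightarrow x_\infty\qquad(t\to0).\tag{4}$$

The map $b\mapsto g_b(w)$ is a local isomorphism at $b=0$ for all but finitely many $w$. Choose a small closed annulus about $t=0$ on which this holds for $w=t^{-k}$. On it, define $\gamma(t,v,\lambda)$ by
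$$g_\gamma(t^{-k})=c_{t,v}(\lambda/t^{m+1}).$$
Then $\gamma(t,v,0)=v$, so Lemma 3.2 applies with $E$ trivial.

For small $\lambda\neq0$, the maps $c_{t,v(t)}(\lambda/t^{m+1})$ on $C_1\setminus\{0\}$ and $g_{u(t)}(t^{-k})$ on $C_0$ therefore glue. By (4), the result extends to a map $\mathbb P^1\to U$. It takes the value $x_\infty$ at $t=0$ and $x$ at $t=\infty$. ∎

### Proof of Theorem B

*Jets.* Blow up a point $x\in\mathcal U$ and delete the strict transform of its fibre. The result is again smooth and surjective over $B$, and its sections are the sections of $\mathcal U$ through $x$. Iterating imposes any finite jet. So it suffices to prove that a section exists.

*Reduction to $B=\mathbb A^1$.* As in [GHS], choose a finite map $B\to\mathbb A^1$ and take the Weil restriction of $\mathcal U$ [BLR, §7.6]. It is smooth and quasi-projective over $\mathbb A^1$, and it has the same sections. It is surjective because $\pi$ is smooth and surjective. Its general fibre is a product of general fibres of $\pi$, hence is $\mathbb A^1$-connected.

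*Existence.* Take an snc compactification $X$ of $\mathcal U$ on which $\pi$ extends to a morphism $X\to\mathbb P^1$. Its general fibre is rationally connected. By [GHS] and [Ko, IV.6.10], there is a section over $\mathbb P^1$ with ample normal bundle. This is a very free curve in the open set $X^{\rm sm}$ where $\pi$ is smooth.

By Theorem C, $X^{\rm sm}$ contains a very free curve through a chosen point of each $\mathcal U_a$, $a\in\Sigma$. A very free curve is not contained in a fibre. Proposition 4.2 gives a section of $\mathcal U$.

*The adelic statement.* Let $B$ be the complement of the omitted places. A basic neighbourhood of an adelic point is specified by a smooth surjective model over $B\setminus\Sigma$, for some finite $\Sigma$, together with jets of local points $x_a$, $a\in\Sigma$, on a regular projective model. Blowing up along $x_a$ often enough imposes the jet and separates $x_a$ from the closure of the boundary. Delete that closure and all but the last exceptional component over each $a$. The resulting model is smooth and surjective over $B$, and its sections lie in the given neighbourhood. ∎

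**Corollary 5.1.** *Let $K$ be the function field of a complex curve and $X$ a smooth projective $K$-variety of dimension at least two. Let $D\subset X$ be a smooth, geometrically rationally connected divisor whose normal bundle is ample, or effective and nontrivial. Then $X\setminus D$ satisfies strong approximation off any nonempty finite set of places.*

*This applies when $X\subset\mathbb P^n$ is a smooth complete intersection with $\sum d_i<n$ and $D$ is a smooth hyperplane section. The bound is sharp.*

*Proof.* We check $\mathbb A^1$-connectedness on a general fibre (compare [CZ2]). There is a very free curve $f:\mathbb P^1\to D$ with $\deg f^*\mathcal O(D)>0$. The class of the extension
$$0\to\mathcal O\to f^*T_X(-\log D)\to f^*T_D\to0$$
maps to this degree in $H^1(\omega_{\mathbb P^1})$, up to sign. So the extension does not split, and its middle term is ample. The curve $f$ is free in $X$, so it deforms off $D$. Now Proposition 3.4 and Theorem B apply.

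For complete intersections, $D$ is Fano when $\sum d_i<n$. When $\sum d_i\ge n$, the divisor $K_X+D$ is nef, so there is no nonconstant log free line. The constant family over $\mathbb A^1$ then fails strong approximation. ∎

## 6. Campana's conjecture

We use the following result of Chen and Tseng.

**Theorem** [CT1, Theorem 1.1]. *Let $X$ be smooth and projective, $D$ a reduced snc divisor, and $C\not\subset D$ an integral curve with $(K_X+D)\cdot C<0$. Through a general point of $C$ there is a rational curve, not contained in $D$, whose normalization meets $D$ in at most one point.*

By [BDPP], a divisor that is not pseudo-effective is negative on a covering family of curves. Together with countability, this gives:

$(*)$ If $K_X+D$ is not pseudo-effective, then $X\setminus D$ has a covering family of nonconstant lines.

### 6.1. An auxiliary variety

Let $(X,\Delta)$ be an orbifold pair, and put $X^\circ=X\setminus\operatorname{Supp}\Delta$. Let $D_1,\dots,D_j$ be the components of finite multiplicity, with equations $s_i\in H^0(\mathcal O(D_i))$. Let $V$ be the variety of tuples
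$$x\in X\setminus\lfloor\Delta\rfloor,\qquad c_i\in\mathcal O(-D_i)|_x,\qquad a_i\in\mathbb C\qquad(1\le i\le j)$$
such that, for every $i$,
$$c_is_i(x)=a_i^{m_i}\quad\text{and}\quad(c_i,s_i(x))\ne(0,0).$$
Each equation can be solved locally for $s_i$ or for $c_i$, so $V$ is smooth.

The projection $\nu:V\to X\setminus\lfloor\Delta\rfloor$ is flat and surjective. Over $X^\circ$ it is the product $X^\circ\times\mathbb A^j$, and $\nu^*D_i$ is $m_i$ times a reduced divisor. If $g$ is a line in $V$ such that $\nu g$ is nonconstant and meets $X^\circ$, then $w\mapsto\nu g(w^{m_1\cdots m_j})$ is a $\Delta$-curve.

Let $V^\times\subset V$ be the open set where all $c_i\ne0$. This is the cyclic cover construction of [LT, CT1].

**Lemma 6.1.** *Suppose $K_X+\Delta$ is not pseudo-effective, and let $W\subset X$ be closed of codimension at least two. Then $V^\times$ has a covering family of lines $g$ such that $\nu g$ is nonconstant and avoids $W$.*

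*Proof.* Let $Y$ be the normalization in $\mathbb C(V)$ of the fibre product of the bundles $\mathbb P(\mathcal O\oplus\mathcal O(-D_i))$. Let $D_Y=Y\setminus V^\times$, with reduced structure. It is the reduced preimage of $\lfloor\Delta\rfloor$ and of the zero and infinity sections. Elsewhere the cover is ramified only over the $D_i$, with index $m_i$.

By the Hurwitz formula, $K_Y+D_Y$ is the pullback of $K_X+\Delta$, so it is not pseudo-effective. The log canonical divisor of an snc compactification of $V^\times$ dominating $Y$ pushes forward to $K_Y+D_Y$. Hence it is not pseudo-effective either, and $(*)$ applies.

The resulting lines are not contracted by $\nu$, because the fibres of $V^\times$ over $X^\circ$ are tori. Their general deformations avoid $\nu^{-1}(W)$. ∎

This proves the "if" direction of Theorem A(1).

### 6.2. The quotient by lines

For a smooth variety $U$, let $L(U)\subset\mathbb C(U)$ be the field of functions that are constant on the general member of every covering family of lines. It is algebraically closed in $\mathbb C(U)$. It does not change when a closed set of codimension at least two is removed from $U$, because log free lines deform away from such a set.

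**Theorem 6.2.** *There is an orbifold pair $(Z,\Delta_Z)$ with $\mathbb C(Z)=L(U)$ such that, after removing a closed set of codimension at least two from $U$, the induced map $\pi:U\to Z$ is a morphism with the following properties.*

1. *If $P$ is a component of $\Delta_Z$ of multiplicity $m_P$, then every component of $\pi^*P$ has coefficient at least $m_P$.*
2. *The general fibre of $\pi$ is $\mathbb A^1$-connected.*
3. *Either $Z$ is a point or $K_Z+\Delta_Z$ is pseudo-effective.*

*Proof.* **Construction and (1).** By flattening and resolution, choose a smooth projective model $Z$ such that no prime divisor of $U$ maps into codimension two. For a prime divisor $P\subset Z$, let $m_P$ be the least coefficient of a component of $\pi^*P$, with $m_P=\infty$ if there is none. Almost all $m_P$ equal $1$. Put $\Delta_Z=\sum(1-1/m_P)P$.

Further blow-ups of $Z$ preserve these multiplicities and give the exceptional divisors multiplicity $\infty$. So we may assume that $\Delta_Z$ has snc support. Remove the indeterminacy locus of $\pi$ from $U$. Then (1) holds, and the general fibre $F$ is irreducible.

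**Proof of (2).** Choose an snc compactification $(X,D)$ of $U$ on which $\pi$ is a morphism. Consider log free maps $f:\mathbb P^1\to X$ that are contracted by $\pi$. We allow any number of contact points, and we allow constant maps. Write
$$f^*\mathcal T=E_f^+\oplus\mathcal O^{n-r},\qquad n=\dim U,$$
with $E_f^+$ ample of rank $r$. Thus $n-r=h^0(f^*\mathcal T^\vee)$.

Choose $f$ with $r$ maximal. Let $H$ be a smooth irreducible neighbourhood of $f$ in its space of log deformations. By semicontinuity, we may assume that all members of $H$ are log free with the same $r$. They are all contracted by $\pi$.

*Claim.* Suppose $f_1$ is log free and contracted, $f_2\in H$, and $f_1(z_1)=f_2(z_2)=x\in U$. Then $E^+_{f_1}|_{z_1}\subset E^+_{f_2}|_{z_2}$ in $T_xU$.

To see this, glue the two domains into a nodal curve $C$. The pullback of $\mathcal T$ to $C$ is globally generated and has no $H^1$. So the map smooths to a log free map $f_3$, which is again contracted. Semicontinuity gives
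$$n-r\le h^0(f_3^*\mathcal T^\vee)\le h^0(C,\mathcal T^\vee|_C)=n-\dim\bigl(E^+_{f_1}|_{z_1}+E^+_{f_2}|_{z_2}\bigr).$$
This proves the claim.

By the claim, the spaces $E_f^+$ for $f\in H$ descend along the smooth evaluation map. They define a rank $r$ subbundle $\mathcal F\subset T_U$ on a dense open set.

Fix distinct points $p,p'$ that are not contact points. On a fibre of $\mathrm{ev}_p:H\to U$, the tangent space is $H^0(E_f^+(-p))$. So the differential of $\mathrm{ev}_{p'}$ on that fibre has image exactly $\mathcal F$. The images of these fibres are therefore $r$-dimensional algebraic varieties tangent to $\mathcal F$, and they cover an open set. Hence $\mathcal F$ is a foliation with algebraic leaves. It has $n-r$ algebraically independent rational first integrals [AD, Lemma 3.2].

A general member $g$ of a covering family of lines is log free, and it is contracted by the definition of $L(U)$. Its differential $\mathcal O(1)=T_{\mathbb P^1}(-\infty)\to g^*\mathcal T$ lands in $E_g^+$. By the claim, $g$ is tangent to $\mathcal F$. So the first integrals lie in $L(U)$, which gives $r\ge\dim F$.

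The map $(\mathrm{ev}_p,\mathrm{ev}_{p'}):H\to U\times_ZU$ has rank $n+r\geq n+\dim F$. It therefore dominates the component whose general fibre over $Z$ is $F\times F$. Proposition 3.4 shows that $F$ is $\mathbb A^1$-connected.

**Proof of (3).** Suppose $d=\dim Z>0$ and $K_Z+\Delta_Z$ is not pseudo-effective. By generic smoothness on divisors attaining the minima $m_P$, there is a closed set $W\subset Z$ of codimension at least two with the following properties.

* Every point outside $W\cup\operatorname{Supp}\Delta_Z$ has a preimage at which $\pi$ is smooth.
* If $1<m_P<\infty$, every point of $P\setminus W$ has a preimage at which $\pi$ has the local form $(x_1^{m_P},x_2,\dots,x_d)$, where $P$ is the first coordinate hyperplane.

Lemma 6.1 gives a covering family of nonconstant maps $c:\mathbb A^1\to Z\setminus(W\cup\lfloor\Delta_Z\rfloor)$ with each $c^*P$ divisible by $m_P$. By the two properties above, such a map lifts to $U$ locally near every point of $\mathbb A^1$.

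For general $c$, resolve the component of $U\times_Z\mathbb A^1$ that dominates $\mathbb A^1$, without changing its general fibres. Local sections lift to the resolution by properness. So the locus where the resolution is smooth over $\mathbb A^1$ surjects onto $\mathbb A^1$.

By (2) and Theorem B, $c$ lifts to a line in $U$ through any chosen point of a general fibre. By countability, $U$ has a covering family of lines not contracted by $\pi$. This contradicts the definition of $L(U)$. ∎

### 6.3. Proof of Theorem A

Assume that $(X,\Delta)$ is slope rationally connected. Apply Theorem 6.2 to the variety $V$ of §6.1. Functions in $L(V)$ are constant on the general fibre $\mathbb A^j$ of $\nu$. So $\pi=\psi\nu$ for a dominant rational map $\psi:X\dashrightarrow Z$. Suppose that $d=\dim Z>0$.

We claim that a local generator of the $\mathbb Q$-line bundle $K_Z+\Delta_Z$ pulls back to a regular orbifold $d$-form in codimension one. Here fractional powers are understood on a local ramified cover. Such a generator has the form
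$$\omega=\prod_h\zeta_h^{1/n_h}\cdot\eta,$$
where the $\zeta_h$ are local equations of the components of $\Delta_Z$, the $n_h$ are their multiplicities, and $\eta$ is a logarithmic $d$-form.

Let $\Gamma=\{x=0\}$ be a prime divisor of $X$, with multiplicity $m\in\{1,2,\dots,\infty\}$ for $\Delta$. Put $t_h=\operatorname{ord}_\Gamma\psi^*\zeta_h$. At a general point of $\Gamma$, the form $\psi^*\eta$ has at most a logarithmic pole. There are three cases.

* If all $t_h=0$, then $\psi^*\omega$ is regular.
* If $m=\infty$, a logarithmic pole is allowed.
* Suppose $m<\infty$ and some $t_h>0$. The divisor $\nu^*\Gamma$ has coefficient $m$, so Theorem 6.2(1) gives $mt_h\ge n_h$. Hence $\psi^*\omega$ lies in $x^{1/m}\Omega_X^d(\log\Gamma)$, which consists of regular orbifold forms.

This proves the claim.

Let $\mathcal G\subset\Omega'$ be the saturated subsheaf generically spanned by forms pulled back from $Z$. By the claim,
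$$c_1(\mathcal G)-\kappa^*\psi^*(K_Z+\Delta_Z)$$
is the class of an effective $\mathbb Q$-divisor. By Theorem 6.2(3), $c_1(\mathcal G)$ is pseudo-effective. Its degree on $\kappa^*\alpha$ is therefore nonnegative for every movable $\alpha$, a contradiction.

Thus $Z$ is a point and $V$ is $\mathbb A^1$-connected. Given a finite subset of $X\setminus\lfloor\Delta\rfloor$, add two distinct points of $X^\circ$ and lift all the points to $V$. Theorem B, applied to $\mathbb A^1\times V$, gives a line through the lifts. By §6.1 it yields a $\Delta$-curve through the given points.

It remains to recall the easy "only if" directions (see [Ca2, §11]). For the general member $g$ of a family of $\Delta$-curves, the orbifold tangent bundle pulls back to a vector bundle on $\mathbb P^1$. Variations of $g$ in the family give sections of this bundle, and $dg$ maps $T_{\mathbb P^1}(-\infty)$ into it.

If the family covers $X$, the bundle is therefore nef of positive degree, so $(K_X+\Delta)\cdot g<0$. If the family joins two general points, the bundle is ample. Then every nonzero subsheaf of $\Omega'$ has negative degree for $\alpha=[g]$. ∎
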